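\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[The intensity of LERW on isoradial graphs]{A local formula for the
intensity of loop-erased random walk on isoradial graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the probability that the loop-erased random walk
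from a vertex to $\infty$ on an isoradial graph uses a given edge. It is a
ratio of two Pfaffians with elementary entries. As applications, we prove the
coincidences between edge intensities that Kenyon and Wilson observed on the
square, triangular and honeycomb lattices, and we find the asymptotics of the
intensity, including the constant, on every isoradial graph with bounded
angles. For example, the walk on $\Z^2$ visits $z$ with probability asymptotic
to $2^{-23/8}\pi^2e^{9\zeta'(-1)}|z|^{-3/4}$.
\end{abstract}
\maketitle

\section{Introduction}

The loop-erased random walk (LERW) is what remains of a random walk when its
cycles are deleted in the order in which they appear. Pemantle \cite{Pem}
identified it with a branch of the uniform spanning tree. Its most basic
statistic is the \textbf{intensity}, the probability that it uses a given edge
or vertex.

Kenyon and Wilson \cite{KW} found a procedure for computing the intensity of
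the walk from the origin to $\infty$ on the square, triangular and honeycomb
lattices. It gives, for instance, the value $5/16$ at a neighbor of the origin
in $\Z^2$. The procedure cuts the lattice open between the origin and the edge,
sums over the ways in which the tree can use the cut edges, and relies on the
symmetries of the lattice. Panova and Wilson \cite{PW} simplified the
individual terms, but their number grows exponentially with the distance. The
tables in \cite{KW} contain families of inequivalent edges with equal
intensities, which were left unexplained.

At a large distance $r$, the intensity on $\Z^2$ is $r^{-3/4+o(1)}$ by work of
Kenyon \cite{K00} (see also \cite{Mas}). For the walk between two boundary
points of a domain in $\Z^2$, Lawler \cite{Law} found the order of magnitude,
and Bene\v s, Lawler and Viklund \cite{BLV} found the asymptotics up to an
undetermined constant factor. For a walk with an interior endpoint, Lawler and
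Viklund \cite{LV} proved the bound $O(r^{-3/4})$ and pointed out that a sharp
estimate was missing.

Here we compute the intensity of the walk to $\infty$ in closed form, for every
edge of an isoradial graph, and deduce both the coincidences and the exact
asymptotics.

We use Kenyon's theorems on the vector bundle Laplacian \cite{K11} and on the
isoradial Green's function \cite{K02}. The connection that we choose is a
limiting case of the one on a pair of pants in \cite[\S5.5--5.6]{KW}, and the
use of a monodromy $-1$ to detect an edge of the walk goes back to
\cite{K00,Law}. The new steps are the exact evaluation of the resulting
Pfaffian and its asymptotic analysis.

\subsection{Isoradial graphs}

Take an edge-to-edge tiling of the plane by rhombi of side $1$, and $2$-color
its vertices. One color class is the vertex set of an \textbf{isoradial graph}
$\G$. The other is the vertex set of the dual $\G^*$, whose elements we call
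faces. The diagonals of a rhombus are an edge $e$ of $\G$ and its dual $e^*$.
If the rhombus has angle $2\theta_e$ at the ends of $e$, then $e$ has
conductance $\tan\theta_e$ and $e^*$ has conductance $c^*_e=\cot\theta_e$.
Throughout we assume that $\eta\le\theta_e\le\pi/2-\eta$ for some $\eta>0$. The
square, triangular and honeycomb lattices have $\theta_e=\pi/4$, $\pi/6$ and
$\pi/3$.

Both $\G$ and $\G^*$ are recurrent, so the weighted spanning tree of $\G$ is
connected and has one end \cite[Theorem~12.4]{BLPS}. Its path from a fixed
vertex $o$ to $\infty$ is the LERW. We write $P(e)$ for the probability that
this path uses $e$, in either direction. The intensity at a vertex $v\ne o$ is
$\frac12\sum_{e\ni v}P(e)$.

\subsection{The local formula}

Let $v\ne o$ be an endpoint of $e$. Take a shortest path of rhombus sides from
$o$ to $v$, with steps $e^{i\phi_1},\dots,e^{i\phi_N}$. Then $N$ is even, and
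the angles $\phi_j$ can be taken in an interval of length less than $\pi$
(Lemma~\ref{paths}). Let $f=v+e^{i\alpha}$ and $f'=v+e^{i\beta}$ be the ends of
$e^*$, where
\begin{equation}\label{lifts}
\beta=\alpha+2\theta_e,\qquad \phi_N-\pi\le\alpha<\beta\le\phi_N+\pi,
\end{equation}
and put $\phi_f=\alpha$, $\phi_{f'}=\beta$. Define
\[
m_0(\delta)=\frac{\delta^2-\pi^2}{2\pi^2}\tan\frac\delta2,\qquad
m_1(\delta)=-\frac{\delta^2}{2\pi^2}\cot\frac\delta2,\qquad
m_2(\delta)=\frac{\delta^2+\pi^2}{2\pi^2}\tan\frac\delta2 .
\]
Let $M$ and $\Lambda$ be the antisymmetric matrices indexed by $f,f',1,\dots,N$
with
\[
M_{xy}=m_n(\phi_y-\phi_x),\qquad \Lambda_{xy}=\phi_y-\phi_x,
\]
where $n$ counts how many of $x,y$ lie in $\{1,\dots,N\}$. Let $B$ be the
$N\times N$ matrix $B_{jl}=\tan\frac12(\phi_l-\phi_j)$. Since $\Lambda$ has
rank $2$, $\Pf(M+R\Lambda)$ is an affine function of $R$. We write $[R]$ for the
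coefficient of $R$.

\begin{theorem}\label{formula}
The intensity of $e$ is
\[
P(e)=\frac1{2\pi}\,\frac{[R]\Pf(M+R\Lambda)}{\Pf B}.
\]
If some of the $\phi_j$ coincide, the right side is understood as a limit.
\end{theorem}

Taking the limit amounts to replacing repeated rows and columns by their
derivatives. Thus $P(e)$ can be computed in a number of operations polynomial
in $N$, and it depends on the graph only through the angles.

\subsection{Applications}

\begin{corollary}\label{coincidence}
Let $f$ be a face at $v\ne o$ which is farther from $o$ than $v$ is, counting
rhombus sides. Let $e_-,e_+$ be the two edges of $f$ at $v$, and suppose that
$\theta_{e_-}=\theta_{e_+}$. Measure the angles $\phi_j$ from the direction
$f-v$. If, after one of them is deleted, they form a multiset symmetric about
$0$, then $P(e_-)=P(e_+)$.
\end{corollary}

In \S\ref{examples} we check that this covers all four families listed in
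\cite{KW}.

\begin{theorem}\label{asymptotics}
Let $r$ be the Euclidean distance from $o$ to $e$. As $r\to\infty$,
\[
P(e)=(1+o(1))\,C\sin\theta_e\;r^{-3/4},\qquad
C=\frac{\pi^2}{8}e^{9\zeta'(-1)}=0.27837\ldots,
\]
uniformly over all edges of all isoradial graphs with a given $\eta$.
\end{theorem}

Here $\zeta$ is the Riemann zeta function. When the lattices are scaled to have
edges of length $1$, the intensity at a vertex $z$ is asymptotic to
$|z|^{-3/4}$ times
\[
2^{1/8}C\approx0.3036,\qquad \tfrac12\,3^{5/8}C\approx0.2766,\qquad
\tfrac{3\sqrt3}4C\approx0.3616
\]
on the square, triangular and honeycomb lattices respectively. As a check, the
edge $(3,2)(3,3)$ of $\Z^2$ has intensity $0.0538\ldots$ by \cite{KW}, and the
asymptotic formula at its midpoint gives $0.0546\ldots$.

We know of no earlier proof that $r^{3/4}P(e)$ converges, even on $\Z^2$. A
universality theorem of the same kind for Ising spin correlations is proved in
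\cite{CIM}. Our proof gives no rate of convergence. We also do not treat bounded
domains, so we do not determine the constant of \cite{BLV}.

\section{A connection with three punctures}\label{connection}

In this section $\G$ is any finite connected weighted graph on the sphere. Its
dual has reciprocal conductances $c^*$, Laplacian $\Delta$, and weighted tree
count $Z^*$. Attach Grassmann variables $\Psi_x=(\psi(x),\bar\psi(x))^T$ to
each dual vertex, with the integral normalized by
$\int e^{\psi D\bar\psi}=\det D$. Given an $\mathrm{SL}_2(\C)$-connection on
$\G^*$, with transport $U_{xy}$ to $x$ from $y$, Kenyon's theorem \cite{K11}
states that
\begin{equation}\label{crsf}
\int\exp\sum_{xy}c^*_{xy}(\Psi_x-U_{xy}\Psi_y)_1(\Psi_x-U_{xy}\Psi_y)_2
=\sum\ \prod_{\text{edges}}c^*\prod_{\text{cycles}}(2-\Tr U).
\end{equation}
The left side is the Pfaffian form of the q-determinant of the Laplacian. The
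sum on the right is over spanning subgraphs with exactly one cycle in each
component, and $U$ is the monodromy of the cycle.

Let $o,v,o'$ be distinct vertices of $\G$. Let $e$ be an edge at $v$, and let
$f,f'$ be the ends of $e^*$ in counterclockwise order about $v$. Draw a simple
curve from $o$ through $v$ to $o'$ which avoids the dual vertices and passes
just once through the face $v$ of $\G^*$. Its parts before and after $v$ are the
first and second \textbf{zippers}. Assume that no dual edge is crossed by both,
and that the first does not cross $e^*$. At a crossing, let $g_+$ and $g_-$ be
the left and right ends of the crossed edge, and set
\[
Q_1=\sum_{\text{first zipper}}c^*\psi(g_+)\psi(g_-),\qquad
Q_2=\sum_{\text{second zipper}}c^*\bar\psi(g_+)\bar\psi(g_-).
\]
Let $\eps=1$ or $-1$ according as $f$ is on the left or right of the curve
where it passes $v$. Define $\eps'$ likewise for $f'$, and put
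\[
\xi=\psi(f)-\eps\bar\psi(f),\qquad \xi'=\psi(f')-\eps'\bar\psi(f').
\]

\begin{proposition}\label{finite}
The probability $p$ that the spanning tree path from $o$ to $o'$ uses $e$ is
\[
p=-\frac1{2Z^*}\int\xi\xi'\exp(\psi\Delta\bar\psi-2Q_1+2Q_2).
\]
\end{proposition}

\begin{proof}
Let the transports to $g_+$ from $g_-$ across the two zippers be
\[
U_1=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad
U_2=\begin{pmatrix}1&2\\0&1\end{pmatrix}.
\]
The exponent in \eqref{crsf} is then $\psi\Delta\bar\psi-2Q_1+2Q_2$. The gauge
change $U_2$, applied at whichever of $f,f'$ lie on the right, turns
$\psi+\bar\psi$ into $\psi-\bar\psi$. So we may assume that $\eps=\eps'=1$, that
$e^*$ has trivial transport, and that the counterclockwise monodromy about $v$
is $W=U_2U_1^{-1}$. We have $\Tr W=-2$ and $(W+1)\Psi=-2(\psi-\bar\psi)(1,1)^T$.
A simple loop has trace $-2$ if it separates $v$ from both $o$ and $o'$, and
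trace $2$ otherwise.

Change the transport to $f$ from $f'$ to $1+t(W+1)$, which has determinant $1$,
and differentiate \eqref{crsf} at $t=0$. On the left this inserts
$2c_e^*\xi\xi'$. On the right, only configurations with a cycle through $e^*$
survive, and the factor of that cycle becomes $-\Tr U-\Tr WU$. Here $WU$ is the
monodromy of the simple loop obtained by pushing the cycle across $v$. The
factor is therefore $-4$ if the cycle separates $o$ from $o'$, and $0$ if it
does not.

In the first case, no disjoint cycle can separate $v$ from both $o$ and $o'$,
so any other cycle has weight $0$. What remains are the dual spanning trees to
which $e^*$ adds a cycle separating $o$ from $o'$. These are the duals of the
trees whose path from $o$ to $o'$ uses $e$. Hence the derivative is
$-4c_e^*Z^*p$.
\end{proof}

\section{The Green's function along the zippers}

We return to an isoradial graph and evaluate the integral in
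Proposition~\ref{finite}.

\subsection{Shortest paths}

From now on, paths consist of rhombus sides. A \textbf{track} is a maximal strip
of rhombi glued along parallel sides. It cuts the plane in two, and a path that
crosses it twice uses two opposite steps. The following fact is known
\cite{K02,BMS}; we prove it in the form that we need.

\begin{lemma}\label{paths}
Any two vertices $x,y$ of the tiling are joined by a path whose steps have
angles in an interval of length $\pi-2\eta$.
\end{lemma}

\begin{proof}
Call a path $\omega$-monotone if its angles are within $\pi/2-\eta$ of $\omega$.
Every vertex lies on a bi-infinite $\omega$-monotone path. Let $S$ be the set of
$\omega$ for which $y$ lies on or to the left of such a path through $x$. By
compactness $S$ is closed, and $S+\pi$ is the corresponding set for the right
side. These two sets cover the circle, so they meet. For $\omega$ in both, $y$
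lies between two monotone paths through $x$. Replacing $\omega$ by $\omega+\pi$
if necessary, we may assume that $y$ is ahead of $x$. A monotone path followed
backwards from $y$ must then meet one of the two before it passes $x$.
\end{proof}

A path with steps in an open half-plane crosses each track separating its ends
once, and crosses no others. So it is a shortest path, and every other shortest
path has the same steps in some order.

\subsection{Discrete exponentials}

Let
\[
u_\phi(s)=\frac{e^{i\phi}-e^s}{e^{i\phi}+e^s}=\tanh\frac{i\phi-s}2,\qquad
t(s,s')=\tanh\frac{s'-s}2 .
\]
Let $E_{xy}$ be the product of $u_\phi$ over the steps of any path from $x$ to
$y$. This is well defined because $u_{\phi+\pi}=1/u_\phi$. If an edge $pp'$ of
$\G$ has the faces $g_+$ on its left and $g_-$ on its right, then $E_{xy}$, as a
function $F$ of either index, satisfies
\begin{equation}\label{CR}
F(p')-F(p)=ic^*\,(F(g_+)-F(g_-)).
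\end{equation}

Given finitely many angles in an interval of length less than $2\pi$, any
product of the corresponding $u_\phi$ is a linear combination of $1$, the
$u_\phi$ and their $\phi$-derivatives. Define a linear functional on these
combinations by $I(1)=0$, $I(u_\phi)=i\phi/2\pi$, and differentiation in $\phi$.
It depends on the real values chosen for the angles. Partial fractions give
\begin{equation}\label{Iuu}
I(u_\phi u_{\phi+\delta})=-\frac\delta{2\pi}\cot\frac\delta2 .
\end{equation}
If the angles lie in $(-\pi,\pi)$ and $h$ vanishes at $\pm\infty$, then
$I(h)=\frac1{4\pi}\int_\R h\,ds$.

Let $a(x,y)$ be half the effective resistance between two vertices of $\G$, or
between two vertices of $\G^*$. Kenyon's formula \cite[Theorem~7.1]{K02} (see
\cite{CS} for nonperiodic graphs) is
\begin{equation}\label{green}
a(x,y)=-I(E_{xy}),
\end{equation}
where the angles of a shortest path are taken in an interval of length less
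than~$\pi$.

Integrals in the variable $k$ will be finite parts at $k=0$. Starting from
$\tan\frac\delta2=\int_\R e^{k\delta}dk/\sinh\pi k$ and integrating by parts, we
find
\begin{equation}\label{mn}
m_n(\delta)=\int_\R e^{k\delta}\,\frac{\cosh^n\pi k}{\sinh^3\pi k}\,dk
\qquad(|\delta|<(3-n)\pi).
\end{equation}
For $|\phi|<\pi$ put $\hat u_\phi(k)=e^{k\phi}$, and extend linearly. The same
integral for the tangent shows that, when $h$ and $h'$ vanish at $\pm\infty$,
\begin{gather}
\hat h(k)=\frac{\sinh\pi k}{2\pi i}\int h(s)e^{-iks}\,ds,\label{hat}\\
\iint h(s)h'(s')\,t(s,s')\,ds\,ds'
=4\pi^2i\int\frac{\hat h(-k)\hat h'(k)}{\sinh^3\pi k}\,dk.\label{parseval}
\end{gather}

\subsection{The zippers}

The formula of Theorem~\ref{formula} involves only differences of angles. So we
may rotate to make $|\phi_j|<\pi/2$, with no side at $v$ in direction $0$.
Continue the path from $v$, always taking a side closest to direction $0$. The
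new angles $\chi_1,\chi_2,\dots$ satisfy $|\chi_j|\le\pi/2-\eta$. Stop at a
vertex $o'$ of $\G$. The whole path from $o$ to $o'$ is a shortest path. Let
$g_1,g_2$ be its faces just before and just after $v$.

To get the zippers, push the path slightly to one side of each face that it
visits. No side at $v$ lies strictly between the directions $0$ and $\chi_1$, so
we can arrange that
\[
\eps=\sign\alpha,\qquad\eps'=\sign\beta .
\]
The first zipper then avoids $e^*$. The only dual edge that both zippers could
cross is $g_1g_2$. If this edge exists and is not $e^*$, we still have a free
choice at $g_1$ or $g_2$, which we use to prevent that.

Let $\langle\cdot\rangle$ be given by Wick's rule, with
$\langle\psi(x)\bar\psi(y)\rangle=R-a(x,y)$ and
$\langle\psi\psi\rangle=\langle\bar\psi\bar\psi\rangle=0$. On a finite graph,
\[
\int Xe^{\psi\Delta\bar\psi}=Z^*\,[R]\langle X\rangle .
\]
Indeed, grounding one vertex through a conductance $1/R$ makes the determinant
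$Z^*/R$. The inverse is $R-a(x,y)$ plus a function of $x$ and a function of $y$,
which do not affect the coefficient of $R$. Now let $R\to\infty$. Exhausting
$\G$ by wired finite graphs and using that the tree has one end, we get
\begin{equation}\label{limit}
P(e)=-\tfrac12\lim_{o'\to\infty}[R]\langle\xi\xi'e^{2Q_2-2Q_1}\rangle .
\end{equation}

Let $p,g,p'$ be consecutive on the path, with $g$ a face. Near $g$ the zipper
crosses the duals of the edges on an arc of $\partial g$ from $p$ to $p'$.
Define $\psi(p')-\psi(p)$ by summing \eqref{CR} along this arc, and likewise for
$\bar\psi$. Whichever side was chosen,
\[
Q_1=i\sum_g\psi(g)(\psi(p')-\psi(p)),\qquad
Q_2=i\sum_g\bar\psi(g)(\bar\psi(p')-\bar\psi(p)).
\]
For $x$ on the first part of the path, give $\psi(x)$ the \textbf{symbol}
$E_{xv}$, with angles $\phi_j$. For $y$ on the second part, give $\bar\psi(y)$
the symbol $E_{vy}$, with angles $\chi_j$. Give $\psi(f)$ and $\bar\psi(f)$ the
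symbols $u_{\alpha-\eps\pi}$ and $u_\alpha$, and similarly for $f'$. We write
$\psi_h$ and $\bar\psi_{\bar h}$ for variables with symbols $h$ and $\bar h$.

\begin{lemma}\label{cov}
Let $\psi_h$ be $\psi(f)$, $\psi(f')$ or a factor in $Q_1$. Let
$\bar\psi_{\bar h}$ be $\bar\psi(f)$, $\bar\psi(f')$ or a factor in $Q_2$. If at
least one of them comes from a zipper, then
\[
\langle\psi_h\bar\psi_{\bar h}\rangle=R\,h(-\infty)\bar h(-\infty)+I(h\bar h).
\]
\end{lemma}

\begin{proof}
We first check that the prescribed angles are valid in \eqref{green}. Between
the two parts of the path they all lie in $(-\pi/2,\pi/2)$. If $f\ne g_1$, a
shortest path to $f$ from a point $x\ne v$ of the first part has a step of angle
$\phi_N$, and all prescribed angles are within $\pi$ of $\phi_N$. If $f=g_1$,
only the $\phi_j$ occur. Paths from $f$ to the second part are treated in the
same way, since $|\alpha-\eps\pi-\chi_1|\le\pi$, and so is $f'$. This proves the
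lemma for two faces.

Next pair a difference $\psi(p')-\psi(p)$ with $\bar\psi(y)$, where $y$ is a
face. The tracks that separate $y$ from some corner of a given rhombus are all
crossed by a shortest path from its farthest corner. So one choice of angles
serves for all four corners, and $x\mapsto I(E_{xy})$ satisfies \eqref{CR} on
that rhombus. Around a face $g\ne y$ these choices can be made consistently, by
keeping the angles of the tracks that separate $g$ from $y$. Summing along the
arc gives the claim. If $g=y$, then $g=g_1$, and by \eqref{Iuu} the covariance is
$i/2\pi$ times the signed angle swept by the arc. This also agrees with the
claim, because the angle prescribed for $g_1$ is $\phi_N+\pi$ when $g_1$ is on
the left and $\phi_N-\pi$ when it is on the right. The case with $\psi$ and
$\bar\psi$ exchanged is the same.

Finally, the two zippers have no edge in common. The transfer current matrices
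of a planar network and its dual are complementary projections, so their
off-diagonal entries are opposite. Together with the factor $i^2$ from
\eqref{CR}, this shows that the covariance of two differences is the
corresponding second difference of $-a$ on $\G$. Now use \eqref{green} on $\G$.
\end{proof}

We represent a product of two variables with symbols $h,h'$ by the kernel
$h(s)h'(s')-h'(s)h(s')$. For a function $H$, put
\[
K[H](s,s')=t(s,s')\,\bigl(1-H(s)H(s')\bigr).
\]
Since $u_\phi(s)-u_\phi(s')=K[u_\phi](s,s')$, the sums defining $Q_1$ and $Q_2$
telescope:
\begin{equation}\label{kernels}
Q_1\text{ has kernel }iK[E_{ov}],\qquad Q_2\text{ has kernel }-iK[E_{vo'}].
\end{equation}

\subsection{Proof of Theorem~\ref{formula}}

The functional $\langle\,\cdot\,e^{2Q_2}\rangle$ obeys Wick's rule, with
covariance $\langle XY\rangle+2\langle XYQ_2\rangle$. We need it on the span of
$\xi$, $\xi'$ and the factors of $Q_1$. By Lemma~\ref{cov} and \eqref{kernels},
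this covariance has the form
\[
C_1(X,Y)+R\bigl(\ell_0(X)\ell_1(Y)-\ell_1(X)\ell_0(Y)\bigr),
\]
where, for $X=\psi_h+\bar\psi_{\bar h}$,
\[
\ell_0(X)=h(-\infty),\qquad
\ell_1(X)=2i\,I\bigl(h(1-E_{vo'})\bigr)+\bar h(-\infty).
\]
The coefficient of $R$ in a Pfaffian of this form depends only on $\ell_0$ and
on the restrictions of $C_1$ and $\ell_1$ to $\ker\ell_0$. On $\ker\ell_0$ the
symbol $h$ decays exponentially at $\pm\infty$, and its angles lie in
$(-\pi,\pi)$. There the contribution of $Q_2$ to $C_1$ is
\[
\frac{i}{8\pi^2}\iint h(s)h'(s')K[E_{vo'}](s,s')\,ds\,ds' .
\]
As $o'\to\infty$, $E_{vo'}\to0$ pointwise and $|E_{vo'}|\le1$. So we may drop
$E_{vo'}$ and use \eqref{parseval} and \eqref{mn}.

In the limit, the restrictions to $\ker\ell_0$ are those of the following forms.
First, $\ell_1(u_\phi)=-\phi/\pi$ and
$\ell_1(\xi)=-(\alpha-\eps\pi)/\pi-\eps=-\alpha/\pi$. Next,
$C_1(u_\phi,u_{\phi+\delta})=-\frac12m_0(\delta)$. With $\delta=\alpha-\phi$,
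formula \eqref{Iuu} gives
\[
C_1(u_\phi,\xi)=-\tfrac12m_0(\delta-\eps\pi)
+\frac{\eps\delta}{2\pi}\cot\frac\delta2=-\tfrac12m_1(\delta),
\]
and similarly for $\xi'$. With $\delta=\beta-\alpha$ we have
$a(f,f')=\frac{\pi-\delta}{2\pi}\tan\frac\delta2$, and
\[
C_1(\xi,\xi')=-\tfrac12m_0\bigl(\delta+(\eps-\eps')\pi\bigr)
-(\eps-\eps')\,a(f,f')=-\tfrac12m_0(\delta),
\]
both when $\eps=\eps'$ and when $\eps=-1$, $\eps'=1$.

Define the antisymmetric form $A=-2C_1$ by these values, and regard $\Lambda$ as
a form in the same way. The limiting covariance is
$-\frac12(A+\frac{2R}\pi\Lambda)$. Let $\E_R$ be given by Wick's rule with
covariance $A+R\Lambda$, and let $Q(K)$ be the quadratic element with kernel
$iK$. After rescaling, \eqref{limit} becomes
\begin{equation}\label{F}
P(e)=F(K[E_{ov}]),\qquad\text{where}\quad
F(K)=\frac1{2\pi}[R]\,\E_R\bigl[\xi\xi'e^{Q(K)}\bigr].
\end{equation}
This is continuous in the $\phi_j$, so it remains to evaluate it when they are
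distinct.

Write $K[E_{ov}]=\sum\kappa_{jl}\,u_{\phi_j}(s)u_{\phi_l}(s')$. At $s'=i\phi_n$
we have $E_{ov}(s')=0$, so the left side is $u_{\phi_n}(s)$. Also
$u_{\phi_l}(i\phi_n)=-iB_{ln}$. Hence $i\kappa=-B^{-1}$. The expansion of the
Pfaffian of a sum now gives, for any $X$ and $Y$,
\begin{equation}\label{pf}
\E_R\bigl[XYe^{Q(K[E_{ov}])}\bigr]=\frac{\Pf(A+B+R\Lambda)}{\Pf B}.
\end{equation}
The numerator is indexed by $X,Y,u_{\phi_1},\dots,u_{\phi_N}$, and $B$ is added
to the last block. Since $m_0(\delta)+\tan\frac\delta2=m_2(\delta)$, the matrix
$A+B$ equals $M$ when $X=\xi$ and $Y=\xi'$. \qed

\section{Examples and coincidences}\label{examples}

For example, take the rectangular lattice whose horizontal edges have
$\theta_e=\theta$, and let $v$ be the right neighbor of $o$. Then $N=2$,
$\phi_1=-\theta$ and $\phi_2=\theta$. The next horizontal edge has
$(\alpha,\beta)=(-\theta,\theta)$, and intensity
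\[
\frac{2\theta\,(m_0-2m_1+m_2)(2\theta)}{2\pi\tan\theta}
=\frac{4\theta^3}{\pi^3\sin^2\theta}.
\]
The two vertical edges at $v$ have intensity
$\frac14-\theta^2/(\pi^2\sin^2\theta)$, and the edge $ov$ has intensity
$\theta/\pi$. Half the sum of these four numbers is
\[
\frac14+\frac\theta{2\pi}
-\frac{\theta^2}{\pi^2\sin^2\theta}\Bigl(1-\frac{2\theta}\pi\Bigr),
\]
in agreement with \cite[\S8.3]{KW}. At $\theta=\pi/4$ this is $5/16$.

\begin{proof}[Proof of Corollary~\ref{coincidence}]
The angles $0,\phi_1,\dots,\phi_N$ belong to a shortest path to $f$, so they lie
in an interval of length less than $\pi$. Hence \eqref{lifts} holds for $e_-$
and $e_+$ with $(\alpha,\beta)=(-2\theta,0)$ and $(0,2\theta)$. By continuity we
may assume that the $\phi_j$ are distinct, with $N-1$ of them symmetric about
$0$.

Write $\xi_\alpha$ for the index of type $f$ with angle $\alpha$. By linearity,
$P(e_+)-P(e_-)$ is given by the Pfaffian whose first two indices are $\xi_0$ and
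$\xi_{2\theta}+\xi_{-2\theta}$. Change basis among the $N-1$ symmetric indices
so that $u_0$ and the sums $u_\phi+u_{-\phi}$ appear. There are $N/2$ of these.
All entries are odd functions of a difference of angles. So these $N/2$ indices,
with the first two, span a zero block of size $N/2+2$. The matrix has size
$N+2$, so its Pfaffian vanishes.
\end{proof}

The families observed in \cite{KW} are listed below, in the coordinates used
there. In each case $f$ is the face between the two edges, the path has $2x-1$
steps of angle $0$, and its other steps are as shown. So the two intensities are
equal for every $x\ge1$.
\begin{center}\small
\begin{tabular}{llll}
lattice & $v$ & other ends of $e_\pm$ & other steps\\ \hline
square & $(x,x-1)$ & $(x,x)$, $(x+1,x-1)$ & one of $-\frac\pi2$\\[2pt]
triangular & $(x,x-1)$ & $(x,x)$, $(x+1,x-1)$
 & $x$ of $-\frac\pi3$, $x-1$ of $\frac\pi3$\\[2pt]
honeycomb & $(3x-1,3x-2)$ & $(3x-1,3x-1)$, $(3x,3x-2)$
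 & $x$ of $-\frac\pi3$, $x-1$ of $\frac\pi3$\\[2pt]
honeycomb & $(3x,1)$ & $(3x+1,2)$, $(3x,0)$
 & $x$ of $-\frac\pi3$, $x+1$ of $\frac\pi3$
\end{tabular}
\end{center}

\section{Asymptotics}

We first evaluate $F$ when all the $\phi_j$ vanish, and then compare a general
path with this one. Throughout, $|\alpha|,|\beta|\le\pi-\eta/2$, and implied
constants depend only on $\eta$.

\subsection{Straight paths}

For an even weight $w$ on $\R$, let
$H_m[w]=\det\bigl[\int k^{2j+2l}w\,dk\bigr]_{0\le j,l<m}$. We need the weights
\[
w_0(k)=\frac k{\sinh\pi k},\qquad w(k)=\frac{k^5\cosh^2\pi k}{\sinh^3\pi k}.
\]
Let $(\cdot,\cdot)$ be the bilinear pairing of $L^2(w)$, and let $\Pi_m$ be the
orthogonal projection onto the even polynomials of degree less than $2m-2$. We
prove the following in the appendix.

\begin{lemma}\label{hankel}
As $m\to\infty$:
\begin{enumerate}
\item $\tau_m:=H_{m-1}[w]/H_m[w_0]\sim2^{1/4}\pi^2e^{9\zeta'(-1)}m^{1/4}$.
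\item $\|(1-\Pi_m)(k^2+\frac14)^{-1}\|^2\sim\pi^3/(256m)$.
\item If $h$ is even, and is analytic and bounded by $(1+|k|)^{-2}$ on
$|\operatorname{Im}k|\le1$, then $\|(1-\Pi_m)h\|=O(m^{-1}\log m)$.
\end{enumerate}
\end{lemma}

Put $K_m=K[u_0^{2m}]$. When $N=2m$ and all $\phi_j\to0$, we can use in
\eqref{pf} the basis of $\phi$-derivatives of $u_\phi$ at $0$, whose transforms
$\hat h$ are $1,k,\dots,k^{2m-1}$. On these, $B$ and $A+B$ are the forms
$\int\hat h(-k)\hat h'(k)\sigma\,dk$ with $\sigma=1/\sinh\pi k$ and
$\sigma=w/k^5$ respectively. Both pair even functions with odd ones. Moreover
$\Lambda(1,k)=1$, and $\Lambda$ vanishes on the higher powers. Thus
$\Pf B=H_m[w_0]$ and
\[
[R]\,\E_R[e^{Q(K_m)}]=\tau_m .
\]
The functional $\E^*[\,\cdot\,]=\tau_m^{-1}[R]\,\E_R[\,\cdot\;e^{Q(K_m)}]$ obeys
Wick's rule, being the limit as $R\to\infty$ of normalized functionals that do.

Its covariance is a Schur complement, which we now write out. For $X=h$ put
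\[
X_0=\hat h(0)+k\,\partial_k\hat h(0),\qquad
\tilde X=\frac{\hat h(k)}{\cosh^2\pi k}-X_0 .
\]
For $X=\xi$ put $X_0=1+\alpha k$ and $\tilde X=e^{k\alpha}/\cosh\pi k-X_0$, and
similarly for $\xi'$. Write $\tilde X=k^2(p_X+kq_X)$ with $p_X$ and $q_X$ even.
In \eqref{pf}, subtract the row and column $X_0$ from $X$, and $Y_0$ from $Y$.
Then $\Lambda$ is supported on the indices $1,k$, and taking the coefficient of
$R$ deletes those two indices. By \eqref{mn}, the entry pairing $X$ with $k^j$
has become $\int\tilde X(-k)k^{j-5}w\,dk$. Therefore
\begin{equation}\label{schur}
\E^*[XY]=A(X-X_0,Y-Y_0)+B(X_0,Y_0)-(\Pi_mp_X,\Pi_mq_Y)+(\Pi_mq_X,\Pi_mp_Y).
\end{equation}

\begin{lemma}\label{straight}
Uniformly in $\alpha$ and $\beta$, we have
$F(K_m)\sim C\sin\theta_e\,(2m)^{-3/4}$.
\end{lemma}

\begin{proof}
For $X=\xi$ and $Y=\xi'$, formula \eqref{mn} shows that the first two terms of
\eqref{schur} add up to $(p_\xi,q_{\xi'})-(q_\xi,p_{\xi'})$. So
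\[
\E^*[\xi\xi']=(p_\xi^\perp,q_{\xi'}^\perp)-(q_\xi^\perp,p_{\xi'}^\perp),
\qquad\text{where }h^\perp=(1-\Pi_m)h.
\]
The only poles of $p_\xi$ and $q_\xi$ in $|\operatorname{Im}k|<3/2$ are at
$\pm i/2$. The functions
\[
p_\xi+\frac{4\cos(\alpha/2)}{\pi(k^2+\frac14)},\qquad
q_\xi+\frac{8\sin(\alpha/2)}{\pi(k^2+\frac14)}
\]
satisfy the hypothesis of Lemma~\ref{hankel}(3), up to a bounded factor. By
parts (2) and (3) of that lemma,
\[
\E^*[\xi\xi']\sim
\frac{32}{\pi^2}\sin\frac{\beta-\alpha}2\cdot\frac{\pi^3}{256m}.
\]
Hence $F(K_m)=\tau_m\E^*[\xi\xi']/2\pi\sim\tau_m\sin\theta_e/(16m)$, and
part (1) finishes the proof.
\end{proof}

\subsection{Perturbing the kernel}

Let $\B=\C u_0\oplus L^1(\R,(1+|s|)ds)$. It contains $u_\phi$ for $|\phi|<\pi$.
We measure kernels in the projective tensor norm of $\B\otimes\B$. On the
$L^1\otimes L^1$ part this is the norm of $L^1((1+|s|)(1+|s'|)\,ds\,ds')$.

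\begin{lemma}\label{taylor}
There is a linear functional $L_m$ of norm $O(\tau_m)$ such that
\[
F(K_m+D)=F(K_m)+L_m(D)+O(\tau_m\|D\|^2)
\]
for every antisymmetric $D$ with $\|D\|\le1$ which is a finite sum of products
of the $u_\phi$, $|\phi|<\pi$, and their $\phi$-derivatives.
\end{lemma}

\begin{proof}
Formula \eqref{hat} defines $\hat h$ for all $h\in\B$. It shows that, for
$X=h$, the coefficients of $X_0$ are $O(\|h\|)$, and
\[
|\hat h-X_0|=O\bigl(\|h\|\min(k^2,1)\cosh\pi k\bigr).
\]
So $|\tilde X|=O(\|X\|\min(k^2,|k|))$. This also holds for $\xi$ and $\xi'$ if we
give them norm $1$. It follows that $p_X$ and $q_X$ have norm $O(\|X\|)$ in
$L^2(w)$. The integral for $A(X-X_0,Y-Y_0)$ converges absolutely and is
$O(\|X\|\|Y\|)$; here we use $|\alpha|,|\beta|\le\pi-\eta/2$. So \eqref{schur}
defines a form on $\B\oplus\C\xi\oplus\C\xi'$ which is bounded uniformly in $m$.
Now
\[
F(K_m+D)=\frac{\tau_m}{2\pi}\sum_{n\ge0}\frac1{n!}\E^*[\xi\xi'Q(D)^n].
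\]
By Hadamard's inequality for Pfaffians, the $n$th term of the sum is at most
$c^{n+1}(2n+2)^{(n+1)/2}\|D\|^n/n!$ for a constant $c$.
\end{proof}

\subsection{Proof of Theorem~\ref{asymptotics}}

Let $v$ be the end of $e$ nearer to $o$. We may take $r=|v-o|$, and we rotate so
that $\sum e^{i\phi_j}=r$. By Lemma~\ref{paths}, the $\phi_j$ lie in an interval
of length $\pi-2\eta$ containing $0$, and $N=O(r)$.

Seen from $v$, the edge $e$ has direction within $\pi/2+O(1/r)$ of $0$. So for
large $r$ we can take $|\alpha|,|\beta|\le\pi-\eta/2$. These values satisfy
\eqref{lifts} for some shortest path. Indeed, if $f$ is farther from $o$ than
$v$, then $|\alpha-\phi_N|<\pi$, and no side at $v$ lies strictly between
$\alpha$ and $\beta$. The same applies to $f'$. If both are nearer, the last
step can come from either of them, and one of the two choices gives
$\alpha=\phi_N-\pi$ or $\beta=\phi_N+\pi$. Thus, by Theorem~\ref{formula} and
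\eqref{pf}, $P(e)=F(K[E])$ with $E=\prod u_{\phi_j}$.

Put $y=re^{-|s|}$. We claim that, for real $s$,
\begin{equation}\label{Ebound}
|E(s)|\le e^{-y},\qquad |E(s)-e^{-2y}|=O(r^{-2}y^3e^{-y}).
\end{equation}
Let $\rho=\sech s<1$ and $T(\phi)=\artanh(\rho\cos\phi)-\rho\cos\phi$. Then
$-\log|E|=\rho r+\sum T(\phi_j)$. The ratio $T(\phi)/\sin\phi$ has period $\pi$
and decreases on $(0,\pi)$. Choose $b\in(0,\pi)$ so that all $\phi_j$ lie in
$[-b,\pi-b]$, and let $c$ be the value of the ratio at the ends of this
interval. Then $T(\phi)\ge c\sin\phi$ on the interval. Since
$\sum\sin\phi_j=0$ and $\rho r\ge y$, the first bound follows. For $|s|\ge1$,
expanding each factor gives $\log E=-2y+O(Ne^{-3|s|})$, which yields the second
bound. For $|s|\le1$ the second bound follows from the first.

Write $r=2(m+\mu)$ with $m$ an integer and $0\le\mu<1$. Put $E_m=u_0^{2m}$ and
$\bar E=(1-\mu)E_m+\mu E_{m+1}$. The bounds \eqref{Ebound} apply to $E_m$ and
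$E_{m+1}$ with $2m$ and $2m+2$ in place of $r$. Therefore
\[
|E_{m+1}-E_m|=O(r^{-1}ye^{-y/2}),\qquad |E-\bar E|=O(r^{-2}ye^{-y/2}).
\]
If $H,H'$ are two of these four functions and $d=H-H'$, then
\begin{multline*}
K[H]-K[H']=d(s)u_0(s')-u_0(s)d(s')\\
-d(s)\bigl[t(s,s')H(s')+u_0(s')\bigr]-\bigl[t(s,s')H'(s)-u_0(s)\bigr]d(s').
\end{multline*}
The first bracket is bounded, and it decays exponentially in $s'$ once
$|s'|>|s|+\log r$. The second is similar. So the norm of this kernel is
$O\bigl(\int(|s|+\log r)^3|d|\,ds\bigr)$. Also,
\[
K[\bar E]-(1-\mu)K_m-\mu K_{m+1}=\mu(1-\mu)\,t(s,s')\,d(s)d(s'),
\qquad d=E_{m+1}-E_m .
\]
Hence $D_1=K[E]-K_m$ and $D_2=K_{m+1}-K_m$ satisfy
\[
\|D_1\|+\|D_2\|=O(r^{-1}\log^3r),\qquad \|D_1-\mu D_2\|=O(r^{-2}\log^3r).
\]
Applying Lemma~\ref{taylor} to $D_1$ and $D_2$, we obtain
\[
P(e)=(1-\mu)F(K_m)+\mu F(K_{m+1})+O(r^{-7/4}\log^6r).
\]
The theorem now follows from Lemma~\ref{straight}. \qed

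\appendix
\section{The Hankel determinants}

The weight $w$ is not classical, but $\log w$ is a linear extrapolation of the
logarithms of two classical weights. So we only need the quadratic term of a
Szeg\H o-type limit theorem. We get it from the variance in a family of tilted
ensembles, a familiar device; see \cite{BD} for its relation to limits of Jacobi
matrices.

\subsection{Classical weights}

The continuous dual Hahn polynomials \cite[\S9.3]{KLS} are orthogonal for
\[
w_{a,b,c}(k)=\frac1{4\pi^2}
\left|\frac{\Gamma(a+ik)\Gamma(b+ik)\Gamma(c+ik)}{\Gamma(2ik)}\right|^2 .
\]
The monic one of degree $n$ in $k^2$ has squared norm
$\pi^{-1}n!\,\Gamma(n+a+b)\Gamma(n+a+c)\Gamma(n+b+c)$. In terms of the Barnes
function $G$, this gives
\begin{equation}\label{hahn}
H_m[w_{a,b,c}]=\pi^{-m}G(m+1)\prod_{p=a+b,\,a+c,\,b+c}\frac{G(m+p)}{G(p)} .
\end{equation}
In the orthonormal basis with alternating signs, multiplication by $k^2$ is a
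Jacobi matrix $J\ge0$. Its diagonal entries are $A_n+C_n-a^2$ and its
off-diagonal entries are $-\rho_n=-\sqrt{A_nC_{n+1}}$, where
$A_n=(n+a+b)(n+a+c)$ and $C_n=n(n+b+c-1)$. Expanding,
\begin{equation}\label{jacobi}
(Jx)_n=-\rho_n(x_{n+1}-x_n)+\rho_{n-1}(x_n-x_{n-1})
-\bigl(\tfrac14+O(n^{-1})\bigr)x_n,
\end{equation}
with $\rho_n=n^2+O(n)$ and $\rho_n-\rho_{n-1}=2n+O(1)$.

\subsection{A second difference}

Let
\[
g(k)=\log\frac{k^2\coth^2\pi k}{k^2+\frac14}
=\sum_{n\ge1}\log\frac{(k^2+(n-\frac12)^2)(k^2+(n+\frac12)^2)}{(k^2+n^2)^2}.
\]

\begin{lemma}\label{szego}
For $a,b,c>0$, as $m\to\infty$,
\[
\frac{H_m[w_{a,b,c}e^{2g}]\,H_m[w_{a,b,c}]}{H_m[w_{a,b,c}e^g]^2}
\longrightarrow G(\tfrac32)^4G(\tfrac52)^4 .
\]
\end{lemma}

\begin{proof}
Embed $\ell^2$ isometrically in $L^2(0,\infty)$ as step functions on the
intervals $[\frac nm,\frac{n+1}m)$. Extend $g(J)$ and $T_p=(J+p^2)^{-1}$ by zero.
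The projection onto the first $m$ coordinates is then induced by
$\Pi=1_{(0,1)}$. By \eqref{jacobi}, $J$ converges on $C_c^\infty(0,\infty)$ to
$-\partial_yy^2\partial_y-\frac14$. Under $y=e^x$ this operator is unitarily
equivalent to $-\partial_x^2$ on $L^2(\R)$, for which these functions are a
core. So $T_p$ converges strongly to $(p^2-\partial_x^2)^{-1}$ for each $p>0$.

As $J$ is tridiagonal, $(1-\Pi)T_p\Pi$ has rank one, and its norm is at most
$p^{-2}$. It converges strongly, as does its adjoint, to a nonzero operator. For
operators of rank one this implies convergence in Hilbert--Schmidt norm. The
series for $g$ gives
\[
g(J)=\int_{1/2}^\infty\operatorname{dist}(p,\Z+\tfrac12)\,(2T_p-4p^2T_p^2)\,dp .
\]
Writing $(1-\Pi)T_p^2\Pi=(1-\Pi)T_p\Pi\cdot T_p\Pi+(1-\Pi)T_p\cdot(1-\Pi)T_p\Pi$
and using dominated convergence, we see that $g(J)$ converges strongly and that
$(1-\Pi)g(J)\Pi$ converges in Hilbert--Schmidt norm.

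Now abbreviate $g=g(J)$, and let $\Phi(\lambda)=\log H_m[w_{a,b,c}e^{\lambda g}]$.
Differentiating twice gives
$\Phi''(\lambda)=\|(1-\Pi^\lambda)g\Pi^\lambda\|_{\mathrm{HS}}^2$, where
$\Pi^\lambda=e^{\lambda g/2}\Pi(\Pi e^{\lambda g}\Pi)^{-1}\Pi e^{\lambda g/2}$ is
the orthogonal projection onto $e^{\lambda g/2}\operatorname{Ran}\Pi$. We have
\[
(1-\Pi^\lambda)g\Pi^\lambda=(1-\Pi^\lambda)e^{\lambda g/2}\cdot(1-\Pi)g\Pi\cdot
(\Pi e^{\lambda g}\Pi)^{-1}\Pi e^{\lambda g/2}.
\]
The outer factors are uniformly bounded and converge strongly with their
adjoints. So $\Phi''(\lambda)$ converges boundedly on $[0,2]$ to the same
expression for the limiting operators.

In the limit, $g$ is the Fourier multiplier $g(k)$, and $\operatorname{Ran}\Pi$
is a Hardy space in $k$. Since $e^{\lambda g/2}$ is the modulus of an invertible
outer function, $\Pi^\lambda$ is conjugate to $\Pi$ by a unimodular multiplier,
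which commutes with $g$. So the limit $V$ of $\Phi''(\lambda)$ does not depend on
$\lambda$, and $\Phi(2)-2\Phi(1)+\Phi(0)\to V$.

By its series, $g$ is convolution with
$-e^{-|x|/2}(1-e^{-|x|/2})^2/(|x|(1-e^{-|x|}))$. Hence
\[
V=\int_0^\infty\frac{e^{-x}(1-e^{-x/2})^4}{x(1-e^{-x})^2}\,dx
=-\sum_{n\ge1}n\sum_{j=0}^4(-1)^j\binom4j\log\Bigl(n+\frac j2\Bigr).
\]
By the Weierstrass product for $G$, this is
$-\sum_j(-1)^j\binom4j\log G(1+\frac j2)$. Finally $G(1)=G(2)=G(3)=1$.
\end{proof}

\subsection{Proof of Lemma~\ref{hankel}}

Put $w_1=w/(k^2+\frac14)$. The reflection formula gives $w_0=w_{0,1/2,1}$, for
which \eqref{hahn} holds by continuity, and
\[
w=w_{1,1,3/2}\,e^g=w_{1/2,3/2,3/2}\,e^{2g},\qquad
w_1=w_{1/2,1,1}\,e^g=w_{1/2,1/2,3/2}\,e^{2g}.
\]
Lemma~\ref{szego} and \eqref{hahn} therefore give
\[
H_m[w]\sim\pi^{-m}G(\tfrac32)^4\,\frac{G(m+1)G(m+\frac52)^4}{G(m+3)},\qquad
H_m[w_1]\sim\pi^{-m}G(\tfrac52)^4\,G(m+\tfrac32)^4 .
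\]

For (1), use $G(m+1+p)\sim G(m+1)\,m!^{\,p}\,m^{p(p-1)/2}$ to get
$\tau_m\sim\pi G(\frac32)^5G(\frac12)\,m^{1/4}$. Then substitute
$G(\frac32)=\sqrt\pi\,G(\frac12)$ and
$G(\frac12)=2^{1/24}\pi^{-1/4}e^{3\zeta'(-1)/2}$.

For (2), expand $(k^2+\frac14)^{-1}$ in the orthonormal even polynomials for
$w$, which are complete because $w$ decays exponentially. By the determinant
formula for orthogonal polynomials, the square of the $n$th coefficient is
\[
\frac{H_{n+1}[w_1]^2}{H_n[w]H_{n+1}[w]}\sim
\frac{\Gamma(\frac32)^8}\pi\,
\frac{\Gamma(n+1)\Gamma(n+2)^2\Gamma(n+3)}{\Gamma(n+\frac52)^4}
\sim\frac{\pi^3}{256\,n^2}.
\]
Now sum over $n\ge m-1$.

For (3), note that $w=O(|\Gamma(3+ik)|^2)$. Normalize the latter weight to have
mass $1$. By the generating function of the Meixner--Pollaczek polynomials
\cite[\S9.7]{KLS}, the $j$th orthonormal coefficient of $e^{iks}$ has squared
modulus $\binom{j+5}j\sech^{12}(s/2)\tanh^{2j}(s/2)$. This is a negative
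binomial law in $j$, with second moment $O(e^{2|s|})$. By Markov's inequality,
$\|(1-\Pi_m)\cos ks\|=O(\min(1,e^{|s|}/m))$. Shifting the contour of the Fourier
integral gives $h(k)=\int\check h(s)\cos ks\,ds$ with
$\check h(s)=O(e^{-|s|})$. Integrating over $s$ proves the claim. \qed

\end{document}
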